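\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\BB}{\mathbb B}
\newcommand{\one}{\mathbf 1}
\newcommand{\Wgt}{\mathsf{Wgt}}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\fh}{\mathfrak h}
\newcommand{\Ppt}{P_{\rm pt}}
\newcommand{\Pint}{P_{\rm int}}

\title[Bounded Wiener densities for polymer weight profiles]{A single piece of Brownian fabric:\\ bounded Wiener densities for polymer weight profiles and the KPZ fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

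\begin{abstract}
Hammond showed that scaled weight profiles in Brownian last passage percolation, begun from initial data of at most linear growth, can be cut into a random number of patches that resemble Brownian bridge in $L^p$ for $p<3$. He conjectured that the uncut profile has a density with respect to Brownian motion that lies in every $L^p$, uniformly in the initial data and the scaling parameter $n$. We prove this comparison, with $p=\infty$, after discarding starting points at macroscopic distance. Doing so changes the profile with probability at most $Ce^{-cn}$, and an example shows that some such correction is necessary. For the KPZ fixed point no correction is needed, and we find the order of the logarithm of the density: it is $-\Delta^{3/2}$, where $\Delta$ is the depth to which the path dips below its higher endpoint. The proofs rest on an identity for signed ensembles of non-crossing curves that substitutes for the Brownian Gibbs property.
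\end{abstract}

\maketitle

\section{Introduction}

\subsection{KPZ universality and Brownian comparison}
Scaled interfaces in the Kardar--Parisi--Zhang (KPZ) class resemble Brownian motion. On an interval of unit order, the resemblance is measured by the density of the interface's increments with respect to Wiener measure. If this density is bounded, then every upper bound on a Brownian probability transfers to the interface at the cost of a constant factor.

For growth from a point, the interface is the top curve of an ensemble with the Brownian Gibbs property \cite{CH}, and the density is well understood \cite{HamReg,CHH,Dau}. For general initial data, no such ensemble is available, and it has been unknown whether the density lies in $L^p$ for even one $p>1$. In this article we show that it is bounded.

\subsection{Brownian last passage percolation and its weight profiles}
Let $B_k$, $k\in\mathbb Z$, be independent two-sided standard Brownian motions. For a block of consecutive integers $J=\{i+1,\dots,i+k\}$ and for $s\le t$, put
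\[
M_J(s,t)=\max_{s=t_0\le\dots\le t_k=t}\ \sum_{l=1}^k\big(B_{i+l}(t_l)-B_{i+l}(t_{l-1})\big),
\]
with $M_J(s,t)=-\infty$ for $s>t$. As in \cite{Ham}, the scaled weight and the weight profile begun from $f:\R\to\R\cup\{-\infty\}$ are
\begin{gather*}
\Wgt_n(x,y)=2^{-1/2}n^{-1/3}\Big(M_{\{0,\dots,n\}}\big(2n^{2/3}x,\,n+2n^{2/3}y\big)-2n-2n^{2/3}(y-x)\Big),\\
w_{n,f}(y)=\sup_x\big(f(x)+\Wgt_n(x,y)\big).
\end{gather*}
For $\Psi\ge1$, let $\cI_\Psi$ be the set of measurable $f$ with $f(x)\le\Psi(1+|x|)$ for all $x$ and $\sup_{[-\Psi,\Psi]}f>-\Psi$. Each class of initial data in \cite{Ham} is contained in one of these.

Theorem 1.2 of \cite{Ham} says that, off an event whose probability is a small negative power of $n$, the profile on $[-1,1]$ is a \emph{patchwork quilt}. It is assembled from a random number of pieces, each of which, after affine adjustment, is comparable to Brownian bridge in $L^p$ for $p<3$. Conjecture 1.3 there asserts that $w_{n,f}-w_{n,f}(-1)$ has a density on $[-1,1]$ with respect to Wiener measure, and that for each finite $p$ its $L^p$ norm is bounded uniformly in $f$ and in high $n$.

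\subsection{The main results}
For a continuous function $g$ on $[a,b]$, define its \emph{dip}
\[
\Delta(g)=\max\{g(a),g(b)\}-\min_{[a,b]}g .
\]

\begin{theorem}\label{t.main}
For each $\Psi\ge1$ there are $n_0,C,c>0$ such that the following holds for $n\ge n_0$ and $f\in\cI_\Psi$. Let $f_n$ equal $f$ on $[-n^{1/3}/100,\,n^{1/3}/100]$ and $-\infty$ elsewhere.
\begin{enumerate}
\item The law of $w_{n,f_n}-w_{n,f_n}(-1)$ on $[-1,1]$ has a density with respect to standard Wiener measure, and its value at $g$ is at most
\[
C\exp\big(-c\min\{\Delta(g)^{3/2},\,n^{1/3}\Delta(g)\}\big).
\]
\item With probability at least $1-Ce^{-cn}$, we have $w_{n,f}=w_{n,f_n}$ throughout $[-1,1]$.
\end{enumerate}
\end{theorem}

Thus the conjecture holds as stated, and even with $p=\infty$, for those $f$ that equal $f_n$. For every $f\in\cI_\Psi$, an event of Wiener measure $\epsilon$ has probability at most $C\epsilon+Ce^{-cn}$ for the increments of $w_{n,f}$. Proposition~\ref{p.counter} will show that the second term cannot be replaced by zero.

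Let $\mathcal L$ be the directed landscape \cite{DOV}. The KPZ fixed point \cite{MQR} begun from $f$ may be written $\fh_t(y)=\sup_x(f(x)+\mathcal L(x,0;y,t))$; see \cite{NQR}.

\begin{theorem}\label{t.fixed}
For $\Psi,L\ge1$ and $t>0$ there are $C,c>0$ such that, for every $f\in\cI_\Psi$, the law of $\fh_t-\fh_t(-L)$ on $[-L,L]$ has a density $\rho$ with respect to Wiener measure of rate two, and almost everywhere
\[
c\,e^{-C\Delta(g)^{3/2}}\ \le\ \rho(g)\ \le\ C\,e^{-c\Delta(g)^{3/2}} .
\]
\end{theorem}

In particular, $\rho\in L^\infty$, and $1/\rho\in L^p$ for every finite $p$. The case $f\equiv0$ is that of the Airy$_1$ process.

The fixed point is finite at time one for the larger class of \emph{finitary} data, those locally bounded above with $(f(x)-x^2)/|x|\to-\infty$ as $|x|\to\infty$. Our last result shows that the conjecture needs its correction, and that it does not extend to this class.

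\begin{proposition}\label{p.counter}
\begin{enumerate}
\item Let $n\ge8$, and let $f$ vanish at $0$ and $n^{1/3}/2$ and be $-\infty$ elsewhere. Then $w_{n,f}$ is discontinuous at $0$ with positive probability. Since this $f$ lies in each of the classes of \cite{Ham}, Conjecture 1.3 there is false when read literally.
\item Let $f(x)=x^2-x^{5/4}$ for $x\ge0$ and $f(x)=-\infty$ for $x<0$. For no $p>1$ do the increments of $\fh_1$ on $[-1,1]$ have an $L^p$ density with respect to Wiener measure of rate two.
\end{enumerate}
\end{proposition}

We do not identify the optimal constants in the exponents of Theorem~\ref{t.fixed}. Nor do we determine where, between linear growth and the last example, boundedness fails.

\subsection{Relation to earlier work}
Calvert, Hammond and Hegde \cite{CHH} replaced Brownian bridge by Brownian motion in the quilt description, retaining the patches. Sarkar and Vir\'ag \cite{SV} proved that the KPZ fixed point from finitary data is absolutely continuous with respect to Brownian motion. Tassopoulos and Sarkar \cite{TS1} then showed that an event of Wiener measure $\epsilon$ has probability $O(\exp(-d\log^r\epsilon^{-1}))$ for some $d>0$ and $r\in(0,1)$. This is the strongest earlier bound for general data that we know of, and it does not place the density in any $L^p$ with $p>1$. In \cite{TS2} they proved mutual absolute continuity and recorded the $L^p$ problem as open.

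The model for Theorem~\ref{t.fixed} is Dauvergne's theorem \cite{Dau} on the Airy line ensemble. It contains the narrow wedge case, with the sharp constant in the exponent.

Our method differs from those of these papers. Signed determinantal measures for growth models go back to Sasamoto \cite{Sas} and underlie \cite{MQR,NQR}. We derive the one we need from Warren's formula \cite{War}, using integration by parts of the kind found in \cite{Joh10}. Bilinear relations for KPZ distribution functions are familiar; see \cite{QR,Rod}. What is new here, as far as we know, is the use of such a relation to bound a path density by probabilities.

\section{A rough guide to the proof}

Write $h$ for the scaled profile. It is the top curve of an ensemble of non-crossing Brownian curves whose boundary weight has \emph{both signs} (Section~\ref{s.signed}). Resampling makes no sense in such an ensemble, but determinantal identities remain valid.

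The density of $h$ at a path $g$ is the signed mass of the other curves lying beneath $g$. It describes a system with one curve \emph{fewer}, and we cannot estimate it directly. A system with one curve \emph{more} is easy to understand: the new curve is a Brownian ceiling $\gamma$, and the mass beneath it is the probability that $h<\gamma$. Jacobi's identity links the two systems (Section~\ref{s.ceiling}). The outcome is roughly
\[
\text{density at }g\ \lesssim\ \frac{\PP(h<g)^2}{\PP(h<\gamma<g)},
\]
up to Gaussian factors that come from the ends of $\gamma$.

If $\min g=-m$, the numerator is at most the square of the probability that $h$ is below $-m$ at one point. The denominator is nearly the probability that $h$ is below $-m$ on an interval. These two probabilities have the same logarithmic order, and indeed the same leading constant (Section~\ref{s.tails}). The square therefore wins, and low paths have small density.

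Paths with a high endpoint are treated by running $\gamma$ over a longer interval, of length about the square root of that height. This produces the exponent $3/2$. Section~\ref{s.final} assembles these estimates, and Section~\ref{s.counter} gives the two examples.

\section{Important tools}

\subsection{Coordinates and constants}
It is convenient to use $N$ lines and the scale $\sigma=N^{1/3}$. For $J=\{i+1,\dots,i+k\}$, set
\[
W_J(x,y)=\sigma^{-1}\Big(M_J(i+\sigma^2x,\ i+k+\sigma^2y)-2k-\sigma^2(y-x)\Big).
\]
If $J'$ is the block that follows $J$, then $W_{J\cup J'}(x,y)=\sup_z(W_J(x,z)+W_{J'}(z,y))$, and the two weights on the right are independent. Put
\[
h_k(y)=\sup_x\big(f(x)+W_{\{1,\dots,k\}}(x,y)\big),\qquad h=h_N,\qquad W=W_{\{1,\dots,N\}} .
\]
In unscaled terms,
\begin{equation}\label{e.Z}
\sigma h(y)=Z_N(t)-N-t\quad\text{at }t=N+\sigma^2y,
\end{equation}
where $Z_k(t)=\sup_x\big(\sigma f(x)+\sigma^2x+M_{\{1,\dots,k\}}(\sigma^2x,t)\big)$. Note that $Z_1\le\dots\le Z_N$.

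Fix $\Psi,L\ge1$. Unless we say otherwise, positive constants $C,c$ depend only on $\Psi$ and $L$ and may change from line to line, and $N\ge N_0(\Psi,L)$. We call $f\in\cI_\Psi$ \emph{admissible} if it is finite at only finitely many points, all in $[-\sigma/50,\sigma/50]$. We write $p_t$ for the centred Gaussian density of variance $t$, and
\[
\omega(r)=\min\{r^{3/2},\sigma r\},\qquad \Lambda(r)=\min\{r^3,\sigma^2r^2\}.
\]
The function $\omega$ is superadditive.

\subsection{One-point estimates}
If $|J|=k$, then $M_J(s,s+d)$ has the law of $\sqrt d\,\lambda_k$, where $\lambda_k$ is the top eigenvalue of a $k\times k$ GUE matrix with entries of unit variance \cite{Bar,GTW}. By \cite[Theorems 1 and 4, and the large deviation bound that follows Theorem 1]{LR}, with absolute constants,
\begin{align}
\PP\big(\lambda_k\ge2\sqrt k(1+\epsilon)\big)&\le Ce^{-ck\max\{\epsilon^{3/2},\epsilon^2\}}&&(\epsilon>0),\label{e.G1}\\
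\PP\big(\lambda_k\le2\sqrt k(1-\epsilon)\big)&\le Ce^{-ck^2\min\{\epsilon^3,\epsilon^2\}}&&(\epsilon>0),\label{e.G2}\\
\PP\big(\lambda_k\le2\sqrt k(1-\epsilon)\big)&\ge ce^{-Ck^2\epsilon^3}&&(0<\epsilon\le c).\label{e.G3}
\end{align}
The bound \eqref{e.G2} is stated there for $\epsilon\le1$. It extends to $\epsilon\le2$ by monotonicity, and beyond because $\lambda_k$ is at least the mean eigenvalue, a centred Gaussian of variance $1/k$.

Accordingly, $W_J(x,y)$ is typically close to $-Q_k(y-x)$, where
\[
Q_k(z)=\sigma^{-1}\big(\sqrt{k+\sigma^2z}-\sqrt k\big)^2=\frac{Nz^2}{\big(\sqrt{k+\sigma^2z}+\sqrt k\big)^2}\qquad(z\ge-k/\sigma^2).
\]
Suprema over $(x,y)$ are always taken over pairs of finite weight. For $k\le3N$,
\begin{equation}\label{e.Q}
\tfrac1{16}\min\{z^2,\sigma|z|\}\le Q_k(z)\le Nz^2/k .
\end{equation}
If $\sigma^2|y-x|\le k/2$, then \eqref{e.G2} gives, with absolute constants,
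\begin{equation}\label{e.low}
\PP\big(W_J(x,y)+Q_k(y-x)\le-r\big)\le C\exp\big(-c\min\{r^3N/k,\ \sigma^2r^2\}\big).
\end{equation}

\subsection{Three Gaussian inequalities}
An event that imposes upper bounds on weights is a decreasing limit of events cut out by finitely many inequalities of the form ``a sum of independent Brownian increments is at most a constant''. To see this, restrict the paths to finer and finer finite grids. Two consequences follow.
\begin{itemize}
\item Such events are positively correlated, by Harris' inequality.
\item For an interval $I$, the function $m\mapsto\PP(\sup_Ih\le-m)$ is log-concave, by Pr\'ekopa's theorem.
\end{itemize}
We also use Gaussian isoperimetry. If $\xi$ is a supremum of Gaussian variables of variance at most $v$ and $\PP(\xi\le u)\ge1/2$, then $\EE e^{\theta(\xi-u)_+}\le2e^{v\theta^2/2}$ for $\theta\ge0$.

\subsection{Reflected Brownian motions}
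Away from the starting times $\sigma^2x$, the vector $Z=(Z_1,\dots,Z_N)$ evolves as Brownian motions, each reflected upwards from its predecessor. Write $\partial^{-1}$ for integration from $-\infty$. By \cite[Section 4]{War}, the transition density of this Markov process is
\begin{equation}\label{e.warren}
r_t(\mathbf z,\mathbf z')=\det\big[(\partial^{k-j}p_t)(z'_k-z_j)\big]_{j,k=1}^N .
\end{equation}

\subsection{The limiting objects}\label{s.limit}
Let $\cS(x,y)=\mathcal L(x,0;y,1)$. We use the following from \cite{DOV}.
\begin{itemize}
\item $W(2x,2y)\to\cS(x,y)$ in law, locally uniformly.
\item The function $\cS(x,y)+(x-y)^2$ is continuous, grows at most logarithmically, and is a stationary Airy$_2$ process $\mathcal A$ in either variable.
\item $\cS(x,y')-\cS(x,y)$ is nondecreasing in $x$ when $y<y'$.
\item $\mathcal L$ has independent increments in time, satisfies the reverse triangle inequality, and is invariant under KPZ scaling.
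\end{itemize}
Finally, $\mathcal A(0)$ has the GUE Tracy--Widom law, and $4^{1/3}\sup_z(\mathcal A(z)-z^2)$ has the GOE one \cite{Joh03,CQR}. The upper tails of $\mathcal A(0)$ and of $\sup_z(\mathcal A(z)-z^2)$ are thus both $\exp(-(\frac43+o(1))r^{3/2})$.

\section{The profile is the top curve of a signed ensemble}\label{s.signed}

On a given interval, let $\BB_{u,v}$ be the law of Brownian bridge from $u$ to $v$, multiplied by the Gaussian transition density from $u$ to $v$.

\begin{definition}
A random continuous function $H$ on $[a',b']$ \emph{tops a signed ensemble} if there are continuous functions $\phi_1,\dots,\phi_N$ of Gaussian decay, and $\psi_1,\dots,\psi_N$ of at most exponential growth, such that the law of $H$ is the $\gamma_1$-marginal of the finite signed measure
\begin{equation}\label{e.signed}
\one\{\gamma_1>\dots>\gamma_N\}\iint\det[\phi_i(u_j)]\det[\psi_i(v_j)]\prod_{j=1}^N\BB_{u_j,v_j}(d\gamma_j)\,d\mathbf u\,d\mathbf v .
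\end{equation}
The integral is over decreasing sequences $\mathbf u$ and $\mathbf v$.
\end{definition}

\begin{proposition}\label{p.signed}
If $f$ is admissible and $-0.9\sigma\le a'<b'$, then $h$ on $[a',b']$ tops a signed ensemble.
\end{proposition}

The proof uses the next lemma, in which $\mathbb O=\{z_1<\dots<z_N\}$.

\begin{lemma}\label{l.parts}
Let $F_1,\dots,F_N,G_1,\dots,G_N$ be smooth, with all derivatives of polynomial growth. Let $w\in\R$ and put
$\mathcal J(\mathbf z)=\det[\partial^{j-1}F_i(z_j)]\det[(-\partial)^{N-j}G_k(z_j)]$.
\begin{enumerate}
\item If the $F_i$ and their derivatives have Gaussian decay at $-\infty$, then
$\int_{\mathbb O\cap\{z_N<w\}}\mathcal J=\det\big[\int_{-\infty}^w(\partial^{N-1}F_i)\,G_k\big]$.
\item If the $G_k$ and their derivatives have Gaussian decay at $+\infty$, then
$\int_{\mathbb O\cap\{z_1>w\}}\mathcal J=\det\big[\int_w^\infty F_i\,(-\partial)^{N-1}G_k\big]$.
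\end{enumerate}
\end{lemma}

\begin{proof}
(1) We proceed in rounds $m=1,\dots,N-1$. In round $m$, we integrate by parts once in each of $z_1,\dots,z_{N-m}$, in this order, moving a derivative from the second determinant to the first.

Consider the boundary terms for $z_j$. Columns $j-1$ and $j$ of the first determinant both carry $j+m-2$ derivatives, so the term at $z_j=z_{j-1}$ vanishes. Columns $j$ and $j+1$ of the second both carry $N-j-m$ derivatives, so the term at $z_j=z_{j+1}$ vanishes. The term at $z_1=-\infty$ vanishes by decay.

The integrand finally becomes $\det[\partial^{N-1}F_i(z_j)]\det[G_k(z_j)]$, and Andr\'eief's identity applies.

(2) Apply (1) after the substitution $z_j\mapsto-z_{N+1-j}$, exchanging the roles of $F$ and $G$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.signed}]
Call a measure on $\mathbb O$ \emph{of type $\phi$} if it has density $\det[\partial^{j-N}\phi_i(z_j)]$, where the $\phi_i$ are smooth and all their derivatives have Gaussian decay.

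At the first starting time, all the $Z_k$ share one value $w$. By \eqref{e.warren}, the law of $Z$ a time $t$ later, if no other starting time intervenes, is of type $\phi$ with $\phi_i=\partial^{N-i}p_t(\cdot-w)$. We examine two operations.

\emph{Passing a further starting time.} Here each $Z_k$ is replaced by $Z_k\vee w$, for some $w$. Suppose that the law just before is of type $\phi$. Integrating the density in the last variable, then the one before, and so on, we see that
\[
\PP(Z\le\mathbf z)=\det[\partial^{j-1-N}\phi_i(z_j)]\qquad(\mathbf z\in\mathbb O),
\]
since each lower limit of integration duplicates a column. The replacement multiplies this distribution function by $\one\{z_1\ge w\}$. Integrating instead in $z_1$, then $z_2$, and so on, we similarly find that
\[
r_t(\mathbf y,\mathbf z')=\int_{\mathbb O}\one\{\mathbf y\le\mathbf z\}\det\big[(\partial^{k-j+1}p_t)(z'_k-z_j)\big]\,d\mathbf z .
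\]
Average this over $\mathbf y$ with the law of $Z\vee w$, and use Lemma~\ref{l.parts}(2) with $F_i=\partial^{-N}\phi_i$ and $G_k=(\partial^{k+1-N}p_t)(z'_k-\cdot)$. The law a time $t$ later is seen to be of type $\tilde\phi$, where
\[
\tilde\phi_i=\partial^N\big(p_t*(\one_{>w}\,\partial^{-N}\phi_i)\big).
\]
This is $p_t*(\one_{>w}\phi_i)$ plus a combination of derivatives of $p_t(\cdot-w)$, so it has the required decay. Hence the law of $Z$ is of some type $\phi$ at any time after the last starting time.

\emph{Capping the top coordinate.} Restrict a measure of type $\phi$ to $\{z_N\le g\}$ and evolve it for time $t$. By Lemma~\ref{l.parts}(1) with $F_i=\partial^{1-N}\phi_i$ and $G_k=(\partial^{k-N}p_t)(z'_k-\cdot)$, the result is of type $p_t*(\one_{\le g}\phi)$.

Now put $\psi_k(z)=(-z)^{N-k}/(N-k)!$. The matrix $[(-\partial)^{N-j}\psi_k(z_j)]$ is triangular with unit diagonal. So, by the same lemma, a measure of type $\phi$ gives $\{z_N\le g\}$ the mass $\det[\int_{-\infty}^g\phi_i\psi_k]$. If $t_0<\dots<t_l$ exceed the last starting time and $Z(t_0)$ is of type $\phi$, it follows that
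\[
\PP\big(Z_N(t_j)\le g_j\ \forall j\big)=\det\bigg[\int_{\{z_j\le g_j\,\forall j\}}\phi_i(z_0)\prod_{j=1}^lp_{t_j-t_{j-1}}(z_j-z_{j-1})\,\psi_k(z_l)\,dz_0\cdots dz_l\bigg].
\]
By the Karlin--McGregor formula and Andr\'eief's identity, this is the mass that \eqref{e.signed} gives to $\{\gamma_1(t_j)\le g_j\ \forall j\}$. These events determine a finite signed measure, so $Z_N$ tops a signed ensemble on $[t_0,t_l]$.

Passing to $h$ by \eqref{e.Z} involves Brownian scaling and a linear shift. These change $\BB_{u,v}$ by exponential factors in $u$ and $v$, which can be absorbed into $\phi$ and $\psi$. Finally, $N+\sigma^2a'\ge N/10$ exceeds every starting time.
\end{proof}

\section{Comparison with a Brownian ceiling}\label{s.ceiling}

Let $H$ top a signed ensemble on $[a',b']$. Let $a'<a<b<b'$, and put $S=a-a'$ and $T=b'-b$. On the space of continuous functions on $[a,b]$, we use the reference measure $\BB=\iint\BB_{x,y}\,dx\,dy$. Under it, the initial value has Lebesgue measure and the increments have Wiener measure.

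Given such a function $g$, write $x=g(a)$, $y=g(b)$ and $\mathsf E_g=\{H<g\text{ on }[a,b]\}$. Define
\begin{align*}
\mathsf k(u,v)&=p_S(u-x)\,p_T(v-y),\\
\tau(u,v)&=\int\one\{\gamma<g\text{ on }[a,b]\}\ \PP\big(H<\gamma\text{ on }[a',b']\big)\,\BB_{u,v}(d\gamma),
\end{align*}
where $\gamma$ runs over $[a',b']$. Extend $g$ to $[a',b']$ by Brownian bridges, independent of everything else, that join $(a',u)$ to $(a,x)$ and $(b,y)$ to $(b',v)$. Let $\vartheta(u,v)$ be the probability that $H$ stays below the extension. Clearly $\vartheta\le\PP(\mathsf E_g)$.

\begin{proposition}\label{p.ceiling}
The restriction of $H$ to $[a,b]$ has a density $D$ with respect to $\BB$. The following hold for almost every $g$.
\begin{enumerate}
\item If $\tau>0$ on $[u_0,\infty)\times[v_0,\infty)$, then, with $U=H(a')\vee u_0$ and $V=H(b')\vee v_0$,
\[
D(g)\le\PP(\mathsf E_g)\ \EE\bigg[\one_{\mathsf E_g}\frac{\mathsf k(U,V)}{\tau(U,V)}\bigg].
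\]
\item If $b'-a'\ge1$ and $\mathcal U$ is a compact interval with $\vartheta\ge1/2$ on $\mathcal U^2$, then
\[
D(g)\ge\min_{\mathcal U^2}\mathsf k\cdot\Big(\tfrac12\PP\big(\mathsf E_g,\ H(a')\in\mathcal U,\ H(b')\in\mathcal U\big)-\PP(H(a')\in\mathcal U)\,\PP(H(b')\in\mathcal U)\Big).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: an algebraic identity.} Let $E$ and $E'$ be spaces of dimension $N+1$ with a bilinear pairing, extended to exterior powers by $\langle e_1\wedge\dots\wedge e_k,e'_1\wedge\dots\wedge e'_k\rangle=\det[\langle e_i,e'_j\rangle]$. Let $\hat\alpha$ and $\hat\beta$ be the wedge products of bases of $E$ and $E'$. Let $\iota$ and $\iota'$ be contractions with linear functionals $\xi$ on $E$ and $\xi'$ on $E'$. For all $\alpha\in\bigwedge^NE$ and $\beta\in\bigwedge^NE'$,
\begin{equation}\label{e.jacobi}
\langle\iota\alpha,\iota'\beta\rangle\,\langle\hat\alpha,\hat\beta\rangle=\langle\alpha,\beta\rangle\,\langle\iota\hat\alpha,\iota'\hat\beta\rangle-\langle\alpha,\iota'\hat\beta\rangle\,\langle\iota\hat\alpha,\beta\rangle .
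\end{equation}
By continuity, it suffices to check this when the matrix $G$ of the pairing is invertible. Then $\langle\iota\hat\alpha,\iota'\hat\beta\rangle=[\xi,\xi']\det G$, where $[\xi,\xi']=\xi'^{\mathsf T}G^{-1}\xi$. The elements $\alpha$ and $\beta$ are contractions of $\hat\alpha$ and $\hat\beta$ with some functionals $\zeta$ and $\zeta'$. Jacobi's formula for minors of an inverse gives
\[
\langle\iota\alpha,\iota'\beta\rangle=\big([\xi,\xi'][\zeta,\zeta']-[\xi,\zeta'][\zeta,\xi']\big)\det G,
\]
and this is \eqref{e.jacobi}.

\emph{Step 2: the choice of spaces.} Let $E$ have a basis $e_0,\dots,e_N$ represented by the functions
\[
e_0=p_S(u-\cdot),\qquad e_i=\int_{-\infty}^u\phi_i(w)\,p_S(w-\cdot)\,dw\quad(1\le i\le N).
\]
Define $E'$ in the same way from $v$, $T$ and $\psi$. Pair functions by
\[
\langle e,e'\rangle=\iint e(z)\,\BB_{z,z'}(\gamma<g\text{ on }[a,b])\,e'(z')\,dz\,dz' ,
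\]
where the bridges run over $[a,b]$. Let $\xi$ and $\xi'$ be evaluation at $x$ and at $y$.

A wedge of $k$ functions is represented by its determinant at $k$ points, and contraction fixes the first of these points. By Karlin--McGregor for Brownian motion killed on $g$, the pairing of two wedges integrates their determinants against $k$ non-crossing curves that stay below $g$ on $[a,b]$.

Put $\alpha_u=e_1\wedge\dots\wedge e_N$ and $\hat\alpha_u=e_0\wedge\alpha_u$. At a decreasing sequence of points, $\alpha_u$ is the signed mass of $N$ non-crossing curves on $[a',a]$ that start below $u$, with weight $\det[\phi_i(u_j)]$, and end at these points. In $\hat\alpha_u$, these curves lie beneath one further curve, which starts at $u$. Define $\beta_v$ and $\hat\beta_v$ on $[b,b']$ in the same way.

Whenever the $N$ original curves are all integrated out under constraints on the highest of them, their signed mass is a probability for $H$. Therefore
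\begin{align*}
\langle\alpha_u,\beta_v\rangle&=\PP\big(\mathsf E_g,\ H(a')\le u,\ H(b')\le v\big)=:F(u,v),\\
\langle\hat\alpha_u,\hat\beta_v\rangle&=\tau(u,v),\\
\langle\iota\hat\alpha_u,\iota'\hat\beta_v\rangle&=\mathsf k(u,v)\,\vartheta(u,v),\\
\langle\alpha_{u'},\iota'\hat\beta_v\rangle&=\int\PP\big(\mathsf E_g,\ H(a')\le u',\ H<\gamma\text{ on }[b,b']\big)\,\BB_{y,v}(d\gamma),
\end{align*}
with a symmetric formula for $\langle\iota\hat\alpha_u,\beta_{v'}\rangle$. In the third line, the further curve follows $g$ on $[a,b]$.

If instead the top original curve follows $g$, we obtain $D_{u,v}(g):=\langle\iota\alpha_u,\iota'\beta_v\rangle$. By \eqref{e.signed}, this is the density with respect to $\BB$ of the restriction of $H$ on the event $\{H(a')\le u,\ H(b')\le v\}$. Its limit as $u,v\to\infty$ is the desired density $D(g)$.

\emph{Step 3: the upper bound.} Since $\partial_ue_i=\phi_i(u)e_0$, the derivative $\partial_u\alpha_u$ is also represented by an element of $\bigwedge^NE$. So \eqref{e.jacobi} applies with $\alpha\in\{\alpha_u,\partial_u\alpha_u\}$ and $\beta\in\{\beta_v,\partial_v\beta_v\}$.

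In all four cases, both factors in the subtracted product are nonnegative. Indeed, $\langle\alpha_{u'},\iota'\hat\beta_v\rangle$ is nonnegative and nondecreasing in $u'$, and likewise for the other factor. Hence, for each $\mathcal D\in\{1,\partial_u,\partial_v,\partial_u\partial_v\}$,
\[
\mathcal DD_{u,v}(g)\le\PP(\mathsf E_g)\,\frac{\mathsf k(u,v)}{\tau(u,v)}\,\mathcal DF(u,v).
\]
Inserting these bounds into
\[
D=D_{u_0,v_0}+\int_{u_0}^\infty\partial_uD_{u,v_0}\,du+\int_{v_0}^\infty\partial_vD_{u_0,v}\,dv+\int_{u_0}^\infty\!\!\int_{v_0}^\infty\partial_u\partial_vD_{u,v}\,dv\,du
\]
proves (1).

\emph{Step 4: the lower bound.} By \eqref{e.signed}, $H(a')$ and $H(b')$ have continuous densities $\pi$ and $\pi'$. In the case $\mathcal D=\partial_u\partial_v$, the subtracted product is at most $\mathsf k(u,v)\pi(u)\pi'(v)$. Also $\tau\le p_{b'-a'}(u-v)\le1$.

For almost every $g$, the function $D_{u,v}(g)$ has nonnegative increments over all rational rectangles, so that $\partial_u\partial_vD_{u,v}(g)\ge0$. On $\mathcal U^2$, then,
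\[
\partial_u\partial_vD_{u,v}(g)\ge\mathsf k(u,v)\Big(\tfrac12\partial_u\partial_vF(u,v)-\pi(u)\pi'(v)\Big)_+ .
\]
Integrating over $\mathcal U^2$ proves (2).
\end{proof}

\section{A low interval is almost as likely as a low point}\label{s.tails}

\subsection{Weights are not too high}
The next lemma passes from points to intervals by adjoining lines on both sides, a device familiar from \cite{BSS}.

\begin{lemma}\label{l.upper}
Let $\delta,\eta\in(0,1/2]$. There are $C,c,N_0$, depending only on $\delta$ and $\eta$, such that for $N\ge N_0$, $\delta N\le k=|J|\le N$, $y_0\in\R$ and $r\ge0$,
\[
\PP\Big(\sup_{x\in\R,\ y\in[y_0,y_0+1]}\big(W_J(x,y)+(1-\eta)Q_k(y-x)\big)>r\Big)\le Ce^{-c\omega(r)} .
\]
\end{lemma}

\begin{proof}
First consider one pair $(x,y)$ and a block $J'$ of $l\le3N$ lines. Put $d=l+\sigma^2(y-x)$ and $R=r+\eta Q_l(y-x)/4$. We claim that
\begin{equation}\label{e.point}
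\PP\big(W_{J'}(x,y)+(1-\eta/4)Q_l(y-x)>r\big)\le Ce^{-c\omega(R)} .
\end{equation}
Apply \eqref{e.G1} with $\epsilon=\sigma R/(2\sqrt{ld})$. If $d\le4l$, then $l\epsilon^{3/2}\ge cR^{3/2}$. If $d>4l$, then $\sigma Q_l(y-x)\ge d/4$, so $l\epsilon^2\ge c\sigma R$. This proves the claim.

Now restrict $x$ to $[x_0,x_0+1]$. Adjoin blocks $J^-$ and $J^+$ of $j=\lceil\eta^2k/100\rceil$ lines before and after $J$. Put $l=k+2j$ and $z_0=y_0+1-x_0$.

The formula for $Q$ gives $Q_k\le(1+2\sqrt{2j/k})^2Q_l\le(1+\eta/3)^2Q_l$. Moreover $\sqrt{Q_l}$ is $C$-Lipschitz on $[-k/\sigma^2,\infty)$. So, throughout the box,
\[
(1-\eta)Q_k(y-x)\le(1-\eta/4)Q_l(z_0)+C .
\]
If the supremum over the box exceeds $r$, choose a witness $(x,y)$ using only the lines of $J$. By \eqref{e.low}, the weights $W_{J^-}(x_0,x)$ and $W_{J^+}(y,y_0+1)$ both exceed $-C$ with conditional probability at least $1/4$. In that case
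\[
W_{J^-\cup J\cup J^+}(x_0,y_0+1)+(1-\eta/4)Q_l(z_0)>r-C .
\]
For $r\ge C$, \eqref{e.point} therefore bounds the contribution of the box by $C\exp(-c\omega(r)-c\omega(Q_l(z_0)))$. Sum over $x_0\in y_0+\mathbb Z$ using \eqref{e.Q}. Smaller $r$ is covered by increasing $C$.
\end{proof}

By \eqref{e.Q}, any fixed multiple of $|z|$ is at most $Q_k(z)/10+C$ when $N$ is large. So, for $f\in\cI_\Psi$ and $N/2\le k\le N$,
\begin{equation}\label{e.hup}
\PP\Big(\sup_{[y_0,y_0+1]}h_k\ge\Psi|y_0|+r\Big)\le Ce^{-c\omega(r)} .
\end{equation}
A union bound then provides a constant $K_0\ge\Psi$ such that
\begin{equation}\label{e.typical}
\PP\big(h_k(y)\le K_0(1+|y|)\text{ for all }y\big)\ge1/2 .
\end{equation}

\subsection{The lower tail}
Let $f$ be admissible and let $I=[-L-1,L+1]$. Put
\[
\Ppt(m)=\sup_{|y|\le L}\PP(h(y)\le-m),\qquad\Pint(m)=\PP\big(\sup_Ih\le-m\big).
\]

\begin{lemma}\label{l.order}
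For $m\ge1$, we have $\Ppt(m)\le Ce^{-c\Lambda(m)}$ and $\Pint(m)\ge ce^{-C\Lambda(m)}$.
\end{lemma}

\begin{proof}
There is $x_0\in[-\Psi,\Psi]$ with $f(x_0)>-\Psi$, so the first bound follows from \eqref{e.low}.

For the second, let $\delta>0$ be a small absolute constant, and adjoin blocks $J^\pm$ of $j=\lceil\delta N\rceil$ lines to $\{1,\dots,N\}$. Let $R_0\le R\le\delta\sigma^2$, where $R_0$ is a large constant. By \eqref{e.G3}, the weight from $0$ to $0$ across all $N+2j$ lines is at most $-R$ with probability at least $ce^{-C_1R^3}$, where $C_1$ is absolute.

Let $V=[-\sqrt{\delta R}/4,\sqrt{\delta R}/4]$. On $V$ we have $Q_j\le R/16$. By \eqref{e.low}, for $x,y\in V$, each of $W_{J^-}(0,x)$ and $W_{J^+}(y,0)$ is at most $-R/3$ with probability at most $Ce^{-cR^3/\delta}$. Choosing a witness as before, we get
\[
\PP\Big(\sup_{V\times V}W\le-R/3\Big)\ge ce^{-C_1R^3}-2Ce^{-cR^3/\delta}\ge e^{-2C_1R^3}.
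\]
By Lemma~\ref{l.upper}, with probability at least $1/2$ we have $W(x,y)\le C-Q_N(y-x)/2$ for all $x\in\R$ and $y\in I$. When both events occur, $f(x)+W(x,y)\le-cR$ for $y\in I$: use the first event for $x\in V$, and the second with \eqref{e.Q} for $x\notin V$. Harris' inequality gives $\Pint(cR)\ge\frac12e^{-2C_1R^3}$. This settles the range $m\le c\sigma^2$, small values being covered by monotonicity.

For $m\ge c\sigma^2$, give each of the $N$ lines the drift $-4m/\sigma^2$ on $[-N,2N]$. Every relevant path lies over this interval and has horizontal length at least $N/2$. So $h$ falls by at least $2m$ on $I$, and by \eqref{e.typical} the event $\sup_Ih\le-m$ now has probability at least $1/2$. The density of this change of measure has second moment $e^{48\sigma^2m^2}$. By Cauchy--Schwarz, $\Pint(m)\ge\frac14e^{-48\sigma^2m^2}$.
\end{proof}

\begin{lemma}\label{l.spread}
For each $\epsilon\in(0,1/10]$ there are $m_0$ and $N_0$, depending on $\epsilon,\Psi,L$, such that $\Ppt(m)\le5\Pint((1-8\epsilon)m)$ for $m\ge m_0$ and $N\ge N_0$.
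\end{lemma}

\begin{proof}
Fix $y_0\in[-L,L]$.

\emph{The case $m\le\sigma^{7/4}$.} We show that a low value at $y_0$ forces the profile to be low a little earlier. Let $J$ be the last $j=\lceil\delta N\rceil$ lines, and write $h'=h_{N-j}$ and $V=[-4\sqrt{\delta m},4\sqrt{\delta m}]$. Consider
\[
A=\big\{h'(z)\le-(1-\epsilon)m+Q_j(y_0-z)\text{ for all }z\in V\big\}.
\]
If $A$ fails at $z$ and yet $h(y_0)\le-m$, then $W_J(z,y_0)+Q_j(y_0-z)\le-\epsilon m$. By independence and \eqref{e.low},
\[
\PP(h(y_0)\le-m)\le\PP(A)+Ce^{-c\epsilon^3m^3/\delta},
\]
with absolute $C$ and $c$, once $N$ is large. By Lemma~\ref{l.order}, we may fix $\delta=\delta(\epsilon,\Psi,L)$ so small that the last term is at most $\Pint(m)$ for $m\ge m_0$.

As $N\to\infty$, we have $Q_j(z)=(1+o(1))z^2/(4\delta)$ uniformly for $|z|\le5\sqrt{\delta m}$. So, for large $m_0$ and $N_0$ and for $y\in I$,
\[
Q_j(y-z)\le5m\quad\text{and}\quad|Q_j(y-z)-Q_j(y_0-z)|\le\epsilon m\qquad(z\in V),
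\]
while $Q_j(y-z)\ge3m$ for $z\notin V$. By \eqref{e.typical} and Lemma~\ref{l.upper}, for a suitable $C_\epsilon$ each of the events
\begin{gather*}
A'=\{h'(z)\le K_0(1+|z|)\ \forall z\},\\
A''=\{W_J(z,y)\le C_\epsilon-(1-\epsilon)Q_j(y-z)\ \forall z\in\R,\ y\in I\}
\end{gather*}
has probability at least $1/2$.

Suppose that $A$, $A'$ and $A''$ all occur, and let $y\in I$. For $z\in V$, the sum $h'(z)+W_J(z,y)$ is at most $-(1-7\epsilon)m+C_\epsilon$. For $z\notin V$, it is at most $C+C_\epsilon-\frac45Q_j(y-z)\le-m$. Thus $\sup_Ih\le-(1-8\epsilon)m$. Harris' inequality gives $\PP(A)\le4\Pint((1-8\epsilon)m)$, as required.

\emph{The case $m>\sigma^{7/4}$.} Put $t_*=N/2$ and $t_0=N+\sigma^2y_0$, and let $t_1$ and $t_2$ equal $N-\sigma^2(L+1)$ and $N+\sigma^2(L+1)$. For $t\ge t_*$,
\[
Z_N(t)=\max_k\big(Z_k(t_*)+M_{\{k,\dots,N\}}(t_*,t)\big).
\]
Let $\varrho=((t_1-t_*)/(t_0-t_*))^{1/2}\in[1-C/\sigma,1]$. By Brownian scaling, $Z_N(t_1)$ has the law of
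\[
\max_k\big(Z_k(t_*)+\varrho M_{\{k,\dots,N\}}(t_*,t_0)\big)\le\varrho Z_N(t_0)+(1-\varrho)Z_N(t_*).
\]
By \eqref{e.typical}, $Z_N(t_*)\le CN$ with probability at least $1/2$. So Harris' inequality and \eqref{e.Z} give
\[
\PP\big(h(-L-1)\le-\varrho m+C\sigma\big)\ge\tfrac12\PP(h(y_0)\le-m).
\]
For $t\in[t_1,t_2]$,
\[
Z_N(t)-Z_N(t_1)\le M_{\{1,\dots,N\}}(t_1,t_2)+\max_{s\in[t_1,t_2]}\big(B_N(s)-B_N(t_2)\big).
\]
The right side is independent of $Z_N(t_1)$. By \eqref{e.G1}, it is at most $C\sigma^{5/2}$ with probability at least $1/2$. Therefore $\PP(h(y_0)\le-m)\le4\Pint(\varrho m-C\sigma^{3/2})$, and $\varrho m-C\sigma^{3/2}\ge(1-\epsilon)m$ for large $N$.
\end{proof}

\begin{proposition}\label{p.ratio}
For $m\ge1$, we have $\Ppt(m)^{4/3}\le Ce^{-c\Lambda(m)}\,\Pint(m+2)$.
\end{proposition}

\begin{proof}
The function $\Phi=-\log\Pint$ is convex and nonnegative. For $m\ge2/\epsilon$, convexity and Lemma~\ref{l.order} give
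\[
\Phi(m+2)-\Phi((1-8\epsilon)m)\le9\epsilon\,\Phi(2m)\le C\epsilon\Lambda(m),
\]
with $C$ independent of $\epsilon$. By Lemma~\ref{l.spread}, $\Ppt(m)\le5e^{C\epsilon\Lambda(m)}\Pint(m+2)$ for large $m$. Multiply by $\Ppt(m)^{1/3}\le Ce^{-c\Lambda(m)}$ and fix $\epsilon$ small. Bounded values of $m$ are covered by Lemma~\ref{l.order}.
\end{proof}

\section{The derivation of the main results}\label{s.final}

\subsection{The density is bounded}

\begin{proposition}\label{p.bound}
Let $f$ be admissible and $-L\le a<b\le L$. The law of $h-h(a)$ on $[a,b]$ has a density with respect to standard Wiener measure that is at most $Ce^{-c\omega(\Delta)}$.
\end{proposition}

\begin{proof}
Given a continuous $g$ on $[a,b]$, put
\[
m=\max\{1,-\min g\},\qquad\ell=-m-1,\qquad X=g(a)-\ell,\qquad Y=g(b)-\ell ,
\]
so that $X,Y\ge1$. We apply Proposition~\ref{p.ceiling}(1) to $h$, with
\[
u_0=K_1S,\qquad v_0=K_1T,\qquad K_1=K_0(L+2)+1 .
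\]
The lengths $S,T\ge2$, with $a-S\ge-0.9\sigma$, will be chosen from a countable set according to $g$. The exceptional null sets therefore cause no difficulty.

\emph{Step 1: a lower bound on $\tau$.} Let the \emph{floor} equal $-m-2$ on $I$ and $K_0(1+|y|)$ off $I$. By \eqref{e.typical} and Harris' inequality, $h$ lies on or below the floor with probability at least $\Pint(m+2)/2$. We estimate the mass of paths $\gamma$ that stay above the floor and below $g$.

On $[a,b]$, ask that $\gamma$ start and end in $[\ell,\ell+1/4]$ and stay in $(\ell-1,\ell+1)$. Such paths have $\BB$-mass at least $c$.

For $u\ge u_0$, the paths on $[a-S,a]$ from $u$ to such a starting value have mass at least $p_S(u-\ell)$. Under the corresponding bridge law, $\gamma(a-1)$ has mean at least $\ell$ and variance in $[1/2,1]$. So it exceeds $K_1$ with probability at least $ce^{-Cm^2}$.

Condition on such a value. For $s\in[1,S]$, the mean of $\gamma(a-s)$ is at least $K_1s$, which exceeds the floor by at least $s$. On $[a-1,a]\subset I$, the mean exceeds the floor by at least one. By the reflection principle, each of these two pieces stays above the floor with probability at least $1-e^{-2}$.

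The interval $[b,b+T]$ is treated in the same way. So, for $u\ge u_0$ and $v\ge v_0$,
\[
\tau(u,v)\ge ce^{-Cm^2}\,\Pint(m+2)\,p_S(u-\ell)\,p_T(v-\ell).
\]

\emph{Step 2: separating the factors.} Put
\[
\chi=\frac{p_S(U-g(a))}{p_S(U-\ell)}=\exp\Big(\frac{X(U-\ell)}S-\frac{X^2}{2S}\Big),
\]
and define $\chi'$ from $Y$, $V$ and $T$ in the same way. Proposition~\ref{p.ceiling}(1) and H\"older's inequality give
\[
D(g)\le Ce^{Cm^2}\,\frac{\PP(\mathsf E_g)^{4/3}}{\Pint(m+2)}\,\|\chi\|_3\,\|\chi'\|_3 .
\]
If $m>1$, then $\PP(\mathsf E_g)\le\Ppt(m)$, and Proposition~\ref{p.ratio} bounds the fraction by $Ce^{-c\Lambda(m)}$. If $m=1$, the same bound follows from Lemma~\ref{l.order}.

\emph{Step 3: the choice of $S$ and $T$.} We show that these may be chosen so that
\begin{equation}\label{e.chi}
\|\chi\|_3\le Ce^{Cm^2-c\omega(X)},\qquad\|\chi'\|_3\le Ce^{Cm^2-c\omega(Y)} .
\end{equation}
Write $U=K_1S+\zeta$, where $\zeta=(h(a-S)-K_1S)_+$. Since $|\ell|X/S\le X^2/(8S)+\ell^2$,
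\begin{equation}\label{e.chi2}
\|\chi\|_3\le\exp\Big(Cm^2+K_1X-\frac{3X^2}{8S}\Big)\,\big\|e^{X\zeta/S}\big\|_3 .
\end{equation}
By \eqref{e.hup}, $\PP(\zeta>r)\le Ce^{-c\omega(r)}$. Hence $\EE e^{\theta\zeta}\le Ce^{C\theta^3}$ for $0\le\theta\le c\sigma$.

Try $S=\lceil K\max\{X^{1/2},X/\sigma\}\rceil$, with $K$ a large constant. Then
\[
X/S\le\sigma/K,\qquad(X/S)^3\le K^{-2}X^2/S,\qquad X^2/S\ge\omega(X)/(2K).
\]
Also $K_1X\le\omega(X)/(16K)+C$ when $N$ is large. So \eqref{e.chi2} gives the first bound in \eqref{e.chi}. The analogous choice of $T$ gives the second.

On the left, this choice is not allowed if it makes $a-S<-0.9\sigma$. In that case $X\ge c\sigma^2$, and we take $S=a+0.9\sigma\in[0.8\sigma,\sigma]$ instead. The paths that define $h(-0.9\sigma)$ have horizontal length at most $0.12N$. So $h(-0.9\sigma)$ is a supremum of Gaussian variables of variance at most $0.12\sigma$. By \eqref{e.typical} and Gaussian isoperimetry,
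\[
\big\|e^{X\zeta/S}\big\|_3\le2\exp(0.18\,\sigma X^2/S^2)\le2\exp(0.225\,X^2/S).
\]
Since $0.225<3/8$ and $X^2/S\ge c\sigma X$, we obtain \eqref{e.chi} again.

\emph{Step 4: integrating out the height.} For large $N$, we have $Cm^2-c\Lambda(m)\le C'-m^2$ for all $m\ge1$. The preceding steps thus yield
\[
D(g)\le C\exp\big(-m^2-c\,\omega(\max\{X,Y\})\big).
\]
Write $\mu=\min g$. Then $m\ge\mu_-$ and $\max\{X,Y\}\ge\Delta(g)+\mu_+$. The density of the increments is the integral of $D$ over vertical translates of $g$. It is therefore at most
\[
Ce^{-c\omega(\Delta(g))}\int_\R e^{-\mu_-^2-c\omega(\mu_+)}\,d\mu\le Ce^{-c\omega(\Delta(g))} .\qedhere
\]
\end{proof}

We record how to remove the assumption of finite support. Choose a countable dense subset of the graph of $f$ that includes a point of $[-\Psi,\Psi]\times(-\Psi,\infty)$. Restricting $f$ to the first $l$ chosen locations gives profiles that increase to the profile of $f$, by continuity of the weights. When the latter is continuous, the convergence is locally uniform by Dini's theorem. This is so for $h$ on $[-L,L]$ when $f$ is supported in $[-\sigma/50,\sigma/50]$, and for $\fh_1$ whenever $f\in\cI_\Psi$.

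An upper or lower bound by a fixed finite measure is preserved under weak convergence: test it on open or closed sets respectively, and use regularity. So our density bounds, being uniform over $\cI_\Psi$, need only be proved for finitely supported $f$.

\begin{proof}[Proof of Theorem~\ref{t.main}]
Take $N=n+1$ and $\kappa=2^{1/2}n^{1/3}/\sigma\in[1,2^{1/2}]$. After relabelling the lines,
\[
\kappa\,w_{n,f}(y)=h(\kappa^2y-\sigma^{-2})+\sigma^{-1},
\]
where $h$ is begun from $\kappa f(\cdot/\kappa^2)\in\cI_{2\Psi}$. The truncation that defines $f_n$ becomes a truncation at a distance between $\sigma/200$ and $\sigma/50$. So (1) follows from Proposition~\ref{p.bound}, with $L=3$, and Brownian scaling.

For (2), we keep these coordinates and rename the new initial data $f$. By Lemma~\ref{l.upper} and \eqref{e.Q}, there is $c_1>0$ such that, outside an event of probability $Ce^{-c\omega(\sigma^2)}=Ce^{-cN}$,
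\[
f(x)+W(x,y)\le-c_1\sigma^2\qquad\text{whenever }|x|\ge\sigma/200\text{ and }|y|\le3 .
\]
On the other hand, take a bounded $x_0$ with $f(x_0)\ge-C$, and follow the last line from $-3$ to $y$. This bounds the truncated profile at $y\in[-3,3]$ from below by $W(x_0,-3)-C\sigma$ plus a standard Brownian increment over $[-3,y]$. By \eqref{e.low} and the reflection principle, this exceeds $-c_1\sigma^2$ for all such $y$, except with probability $Ce^{-c\sigma^4}$. When both estimates hold, the discarded starting points play no role.
\end{proof}

\subsection{The KPZ fixed point}

\begin{proof}[Proof of Theorem~\ref{t.fixed}]
By scaling and the approximation above, we may suppose that $t=1$ and that $f$ has finite support. Write $\fh=\fh_1$, and let $h$ be begun from $f(\cdot/2)$. These data are admissible, with parameter $2\Psi$, for large $N$, and $h(2\,\cdot)\to\fh$ in law. Since $\omega(r)$ increases to $r^{3/2}$ as $N\to\infty$, the upper bound follows from Proposition~\ref{p.bound} on $[a,b]=[-2L,2L]$.

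For the lower bound, let $r\ge2L$ and $w=Kr^2$, with $K$ a large constant. We first check that high values of $\fh$ at $r$ and $-r$ are strongly correlated. We have
\[
\fh(y)\le\Psi(1+|y|)+\max_\pm\ \sup_z\big(\cS(y+z,y)\pm\Psi z\big),
\]
and each supremum has the law of $\Psi^2/4+\sup_z(\mathcal A(z)-z^2)$. By Subsection~\ref{s.limit}, for $y=\pm r$,
\begin{equation}\label{e.single}
\PP(\fh(y)\ge w)\le e^{-1.2w^{3/2}},\qquad\PP(\fh(y)\ge2w)\le e^{-3w^{3/2}} .
\end{equation}
Next take $x_0\in[-\Psi,\Psi]$ with $f(x_0)>-\Psi$. Then
\[
\fh(\pm r)\ge-\Psi+\mathcal L(x_0,0;0,\tfrac12)+\mathcal L(0,\tfrac12;\pm r,1).
\]
With probability at least $1/2$, the last term exceeds $-2r^2-C$ for both signs. The middle term is independent of it and has the law of $2^{-1/3}\mathcal A(0)-2x_0^2$. Since $\frac43\sqrt2\,(1.01)^{3/2}<2$, asking the middle term to exceed $1.01w$ gives
\begin{equation}\label{e.joint}
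\PP\big(\fh(r)>w,\ \fh(-r)>w\big)\ge e^{-2w^{3/2}} .
\end{equation}

Apply Proposition~\ref{p.ceiling}(2) to $h$, with $[a',b']=[-2r,2r]$ and $\mathcal U=[w,2w]$. Consider paths $g$ on $[a,b]$ such that
\[
\Delta(g)\le r^2,\qquad K'w\le\min g\le K'w+1,
\]
where $K'\ge1$ is another large constant. Let $N$ be large in terms of $r$ and $f$.

By \eqref{e.hup}, $h<w/2$ on $[a',b']$ with probability at least $3/4$. The two extending bridges have endpoints at least $w$ and duration at most $2r$, so they stay above $w/2$ with probability at least $3/4$. Hence $\vartheta\ge1/2$ on $\mathcal U^2$.

Again by \eqref{e.hup}, $\PP(\mathsf E_g^c)\le e^{-3w^{3/2}}$ if $K'$ is large. By \eqref{e.single}, \eqref{e.joint} and weak convergence, the bracket in Proposition~\ref{p.ceiling}(2) is therefore at least
\[
\tfrac12\big(e^{-2w^{3/2}}-3e^{-3w^{3/2}}\big)-e^{-2.4w^{3/2}}-o(1),
\]
where the last term tends to zero as $N\to\infty$, uniformly in $g$. This is at least $e^{-Cr^3}$. Finally, $S=T\in[r,2r]$, and all the heights involved are $O(r^2)$, so $\mathsf k\ge e^{-Cr^3}$ on $\mathcal U^2$.

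Thus $D(g)\ge e^{-Cr^3}$ for almost every such $g$. Integrating over the permitted unit range of $\min g$, we see that the increments of $h$ have density at least $e^{-Cr^3}$ on $\{\Delta\le r^2\}$. This passes to the limit $N\to\infty$. Taking $r=\lceil\max\{2L,\Delta(g)^{1/2}\}\rceil$ completes the proof.
\end{proof}

\section{Two examples: the proof of Proposition~\ref{p.counter}}\label{s.counter}

(1) The starting point $n^{1/3}/2$ is unavailable when $y<0$. At $y=0$, it offers a vertical path, of weight $-2^{-1/2}n^{2/3}$. The variable $\Wgt_n(0,0)$ is an affine image of a GUE top eigenvalue, so it is smaller than this with positive probability. On that event, $w_{n,f}(0-)=\Wgt_n(0,0)<w_{n,f}(0)$.

(2) Write $\mathcal A(x)=\cS(x,0)+x^2$, so that $\fh_1(0)=\max_{x\ge0}(\mathcal A(x)-x^{5/4})$. Let $z$ be large and put $T=z^{5/8}$. With probability at least $1/2$,
\[
\max_{0\le x\le3z/4}\big(\mathcal A(x)-x^{5/4}\big)<T^2\qquad\text{and}\qquad\mathcal A(z\pm T)\ge-T^2 .
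\]
This event depends only on $\mathcal A$ outside $(z-T,z+T)$. Condition on those values. By the Brownian Gibbs property and monotonicity \cite{CH}, the process $\mathcal A(x)-(x-z)^2$ on $[z-T,z+T]$ dominates a Brownian bridge of rate two with both endpoints at $-2T^2$. So $\mathcal A(z)\ge2T^2$ with conditional probability at least $ce^{-CT^3}$.

When all this occurs, the maximizer defining $\fh_1(0)$ exceeds $3z/4$. The monotonicity of increments of $\cS$ then gives
\[
\fh_1(1)-\fh_1(0)\ge\cS(3z/4,1)-\cS(3z/4,0).
\]
The right side has the law of $\cS(0,1)-\cS(0,0)+3z/2$. By Theorem~\ref{t.fixed} for the narrow wedge, it is below $z$ with probability at most $Ce^{-cz^2}$. Therefore
\[
\PP\big(\fh_1(1)-\fh_1(0)\ge z\big)\ge ce^{-Cz^{15/8}}-Ce^{-cz^2}.
\]
A density in $L^p$ with $p>1$ would, by H\"older's inequality, force this probability to have Gaussian decay in $z$. This is a contradiction. \qed

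\end{document}
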